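\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\n}{\mathfrak n}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tor}{\operatorname{Tor}}
\begin{document}

\begin{center}{\Large\bf A Cyclic Homology Obstruction to Polynomial
Crystallographic Actions of a Given Degree}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\large\bf Abstract}\end{center}

In this paper, we show that the polynomial version of Milnor's problem has
a negative answer in every fixed degree. For each $k\geq1$, we construct a
torsion-free polycyclic group which has no crystallographic action on a real
affine space by polynomial maps of degree at most $k$. This remains true
after taking the direct product with any virtually polycyclic group and
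passing to a subgroup of finite index. Moreover, the degree needed for the
groups modelled on nilpotent Lie groups of class $c\geq 2$ grows linearly in
$c$: it lies between $\lfloor (c+1)/3\rfloor$ and $c-1$. The obstruction comes
from Connes' periodicity operator on the cyclic homology of a
finite-dimensional nilpotent algebra.

\section{Introduction}

Crystallographic actions arose in the study of flat manifolds. An action of a
discrete group is called crystallographic if it is properly discontinuous and
has compact quotient. In 1977, Milnor asked whether every torsion-free
virtually polycyclic group has such an action on some $\R^n$ by affine maps
([1]). The question is closely tied to the theory of left-symmetric algebras
(see [2]). The answer is positive for nilpotent groups of class at most three
([3]), but Benoist gave a counterexample in general ([4], see also [5]).

One can relax the question by allowing polynomial maps. Let ${\rm P}(\R^n)$
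be the group of polynomial bijections of $\R^n$ with polynomial inverse. For a
virtually polycyclic group $\Gamma$, set
\begin{equation}
\delta(\Gamma)=\min_\rho\ \sup_{\gamma\in\Gamma}\ \deg\rho(\gamma),
\end{equation}
where $\rho:\Gamma\rightarrow{\rm P}(\R^n)$ runs over the crystallographic
actions. Milnor's question is whether $\delta(\Gamma)\leq1$.

Much is known about upper bounds. Dekimpe, Igodt and Lee bounded
$\delta(\Gamma)$ for nilpotent groups in terms of the class ([6]). Dekimpe and
Igodt proved that $\delta(\Gamma)$ is always finite ([7]), and bounds in terms
of the Hirsch length followed ([8]). Benoist and Dekimpe proved that any two
polynomial crystallographic actions of bounded degree of a virtually
polycyclic group are conjugate in ${\rm P}(\R^n)$ ([9]).

Later, it was shown that every virtually polycyclic group acts
crystallographically on a simply connected nilpotent Lie group $N$ through
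$N\rtimes{\rm Aut}(N)$ ([10-11]). We say that $\Gamma$ has {\it class at most}
$c$ if $N$ can be chosen of nilpotency class at most $c$. In exponential
coordinates, the Baker-Campbell-Hausdorff formula then gives
\begin{equation}
\delta(\Gamma)\leq c-1\qquad(c\geq2).
\end{equation}
However, all these bounds grow with the group, while the counterexamples in
[4-5] only give $\delta(\Gamma)\geq2$. We know of no better lower bound in the
literature. Thus the problem is whether a single degree, for example two, is
enough for all virtually polycyclic groups.

In this paper, we prove that no degree is enough, and that the bound (1.2) has
the right order of growth.

\medskip
\noindent{\bf Theorem}\quad{\it For every $k\geq1$, there is a torsion-free
polycyclic group $\Gamma_k$ of class at most $3k+2$ with the following
property. If $\Lambda$ is any virtually polycyclic group and $\Gamma'$ has
finite index in $\Gamma_k\times\Lambda$, then $\delta(\Gamma')\geq k+1$.}
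\medskip

Since $\Lambda$ is arbitrary, the dimension of the space is not bounded, so the
theorem does not follow from a lower bound on the dimension of faithful
modules, which is the method of [4-5]. Our idea is to bound weights instead of
dimensions, using the fact that a nonzero polynomial of degree at most $k$
vanishes to order at most $k$ at every point.

Furthermore, for a central extension of a matrix Lie algebra of the kind
studied by Kassel and Loday ([12]), a bound on the weights forces a power of
the periodicity operator to kill the defining cyclic cocycle. The computation
is an algebraic form of Connes' computation of the character of a Fredholm
module ([13], see also [14]). By Goodwillie's theorem, the periodicity operator
vanishes for positively graded algebras ([15]), so we need a nilpotent algebra
which is far from being graded. We obtain it as a subquotient of the group
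algebra of a Heisenberg group times $\Z$. This choice rests on Burghelea's
description of the periodicity operator of a group algebra by Euler classes
([16]), although the proof does not use that description.

Section 2 passes from polynomial actions to graded modules. Section 3 derives
the obstruction in cyclic homology. In Section 4, we construct the algebra and
prove the theorem. Section 5 collects the conclusions.

Unless otherwise stated, algebras and tensor products are over $\Q$.

\section{Polynomial actions and graded modules}

Let $\varepsilon_1,\dots,\varepsilon_r$ be the standard basis of $\Z^r$. We use
the norm
\begin{equation}
|\mu|=\frac12\sum_{i=1}^r|\mu_i|,\qquad \mu\in\Z^r,
\end{equation}
so that $|\varepsilon_i-\varepsilon_j|=1$ for $i\neq j$. Let
$\n=\bigoplus_\alpha\n_\alpha$ be a finite-dimensional nilpotent Lie algebra
graded by $\Z^r$, all of whose weights satisfy $|\alpha|\leq1$. Let $N$ be the
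simply connected Lie group of $\n_\R=\n\otimes\R$.

We attach a polycyclic group to $\n$. After multiplying a homogeneous basis of
$\n$ by a sufficiently divisible integer, it spans a lattice $\mathfrak l$ such
that $\mathfrak l\otimes_\Z\Z[\sqrt2]$ is closed under the
Baker-Campbell-Hausdorff product. Through the two real embeddings of
$\Q(\sqrt2)$, this gives a cocompact lattice $\Delta$ in $N\times N$. Put
$\eta=3+2\sqrt2$, whose conjugate is $\eta^{-1}$. For $m\in\Z^r$, let $s_m$ be
the automorphism of $N\times N$ which multiplies the two copies of $\n_\alpha$
by $\eta^{\langle m,\alpha\rangle}$ and $\eta^{-\langle m,\alpha\rangle}$
respectively. It preserves $\Delta$. Hence
\begin{equation}
\Gamma(\n)=\Delta\rtimes\Z^r
\end{equation}
is a torsion-free polycyclic group. It acts crystallographically on
$(N\times N)\times\R^r$ by
\begin{equation}
(\gamma,m)\cdot(g,y)=(\gamma\, s_m(g),\ y+m).
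\end{equation}
In particular, its class is at most the nilpotency class of $\n$.

\medskip
\noindent{\bf Claim 1}\quad{\it Let $\Lambda$ be virtually polycyclic, let
$\Gamma'$ have finite index in $\Gamma(\n)\times\Lambda$, and suppose that
$\delta(\Gamma')\leq k$. Then for every nonzero $z\in\n_0$, there is a
$\Z^r$-graded $\n_\R$-module $M$ such that
\begin{equation}
zM_0\neq0,\qquad M_\mu=0\ \ \text{whenever}\ |\mu|>k.
\end{equation}}

In fact, by [7], $\Lambda$ has a polynomial crystallographic action of bounded
degree on some $\R^h$. Together with equation (2.3), this gives such an action
of $\Gamma'$ on
$$X=N\times N\times\R^r\times\R^h.$$
Here we use the {\it standard coordinates}: the exponential coordinates in a
homogeneous basis on each copy of $N$, and the usual coordinates on the other
factors. Let $o$ be their origin. By the uniqueness theorem of [9], there is
another polynomial coordinate system $x_1,\dots,x_n$ on $X$ in which every
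element of $\Gamma'$ has degree at most $k$. Let a transformation $\gamma$ act
on functions by $\gamma f=f\circ\gamma^{-1}$, and set
\begin{equation}
M={\rm span}_\R\{\gamma x_i\mid\gamma\in\Gamma',\ 1\leq i\leq n\}.
\end{equation}
Then $M$ is $\Gamma'$-stable and consists of polynomials of degree at most $k$
in $x_1,\dots,x_n$.

The lattice $\Gamma'\cap\Delta$ is Zariski dense in $N\times N$ ([17], Chapter
II). Hence $M$ is stable under left translations by $N\times N$. We regard it
as an $\n_\R$-module through the first factor.

Next, $\Gamma'$ contains $e\Z^r$ for some $e\geq1$. An element $m\in e\Z^r$
acts on polynomial functions as the product of the diagonalizable operator
$s_m$ and a locally unipotent translation commuting with it. By the Jordan
decomposition, $M$ is stable under $s_m$. Therefore
$M=\bigoplus_{\mu\in\Z^r}M_\mu$, where $s_m$ acts on $M_\mu$ by
$\eta^{\langle m,\mu\rangle}$, and $\n_\alpha M_\mu\subset M_{\mu+\alpha}$.

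Every standard coordinate has a weight of norm at most $1$. So a monomial of
weight $\mu$ in these coordinates has degree at least $|\mu|$, and every
$f\in M_\mu$ vanishes at $o$ to order at least $|\mu|$. The order of vanishing
does not depend on the coordinate system. Since $f$ has degree at most $k$ in
the $x_i$, we get $M_\mu=0$ for $|\mu|>k$.

Finally, the vector field defined by $z$ is nonzero at $o$, so
$(zx_i)(o)\neq0$ for some $i$. Let $f$ be the component of $x_i$ in $M_0$.
Functions of nonzero weight vanish at $o$ and $z$ has weight zero. Hence
$(zf)(o)=(zx_i)(o)\neq0$. This proves Claim 1.

\section{Graded modules and cyclic homology}

We recall some notation from [18]. For an associative algebra $A$, not
necessarily unital, put $\tilde A=\Q1\oplus A$ and
$C_j(A)=\tilde A\otimes A^{\otimes j}$. This is the normalized Hochschild
complex of $\tilde A$. It carries the operators
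\begin{align}
b(a_0,\dots,a_j)&=\sum_{i=0}^{j-1}(-1)^i(a_0,\dots,a_ia_{i+1},\dots,a_j)
+(-1)^j(a_ja_0,a_1,\dots,a_{j-1}),\\
B(a_0,\dots,a_j)&=\sum_{i=0}^{j}(-1)^{ij}(1,a_i,\dots,a_j,a_0,\dots,a_{i-1})
\qquad(a_0\in A),
\end{align}
with $B(1,a_1,\dots,a_j)=0$. They satisfy $b^2=B^2=bB+Bb=0$.

A cyclic 1-cocycle on $A$ is a skew-symmetric bilinear form $\omega$ with
$$\omega(a_0a_1,a_2)+\omega(a_1a_2,a_0)+\omega(a_2a_0,a_1)=0.$$
We regard it as a linear form on $C_1(A)$ by setting $\omega(1,a)=0$. We call
$\omega$ {\it $k$-essential} if there are chains $c_{2j+1}\in C_{2j+1}(A)$,
$0\leq j\leq k$, such that
\begin{equation}
bc_1=0,\qquad Bc_{2j-1}+bc_{2j+1}=0\ \ (1\leq j\leq k),\qquad\omega(c_1)\neq0.
\end{equation}
In other words, $\omega$ is nonzero on the image of the $k$-th power of the
periodicity operator.

Now let $A$ be finite-dimensional and nilpotent. Write $E_{ij}(a)$ for the
$r\times r$ matrix with entry $a$ in position $(i,j)$ and zero elsewhere. The
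space $\n(A,\omega,r)=M_r(A)\oplus\Q z$ is a nilpotent Lie algebra, with $z$
central and
\begin{equation}
[E_{ij}(a),E_{lm}(a')]=\delta_{jl}E_{im}(aa')-\delta_{mi}E_{lj}(a'a)
+\delta_{jl}\delta_{mi}\,\omega(a,a')z
\end{equation}
(cf. [12]). We give $E_{ij}(a)$ the weight $\varepsilon_i-\varepsilon_j$ and
$z$ the weight zero. Then Section 2 applies to it.

\medskip
\noindent{\bf Claim 2}\quad{\it Let $k\geq1$, let $\omega$ be $k$-essential,
and let $\n=\n(A,\omega,2k+2)$. Then no graded $\n_\R$-module satisfies
equation (2.4).}
\medskip

In fact, suppose that $M$ is such a module, and put $r=2k+2$. Choose
$f\in M_0$ and $\ell\in M^*$ with $\ell(zf)=1$. The linear form
$\varphi(u)=\ell(uf)$ on the enveloping algebra $U(\n_\R)$ satisfies
\begin{equation}
\varphi(z)=1,\qquad \varphi(uv)=0\ \ \text{if $v$ has weight $\mu$ with
$|\mu|>k$}.
\end{equation}
The symmetric group $S_r$ acts on $\n$ by permuting the indices and fixing $z$.
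Averaging over it preserves equation (3.5). So we may assume that $\varphi$ is
$S_r$-invariant.

We encode some values of $\varphi$ by cyclic words in two symbols $P,Q$. Let
$2\leq m\leq r$, let $a_1,\dots,a_m\in A$, and let
$e_1,\dots,e_m\in\{P,Q\}$ be not all equal. Subscripts are read modulo $m$.
Choose distinct indices $i_1,\dots,i_m$ and put $y_l=E_{i_li_{l+1}}(a_l)$.
Multiply $y_1,\dots,y_m$ in $U(\n_\R)$ in an order such that, for every $l$,
\begin{center}
$y_l$ stands to the left of $y_{l+1}$ if $e_l=P$, and to its right if $e_l=Q$.
\end{center}
Such an order exists because both symbols occur. The product $y$ does not
depend on the chosen order, since factors which are not cyclically adjacent
have disjoint indices and commute. Set
\begin{equation}
\langle a_1e_1a_2e_2\cdots a_me_m\rangle=(-1)^{\#\{l\,\mid\, e_l=Q\}}\varphi(y).
\end{equation}
By $S_r$-invariance, this number is independent of the indices and is unchanged
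by cyclic rotation of the word. It obeys three further rules.

First, whenever both symbols occur in the word on the right hand side,
\begin{equation}
\langle\cdots aPa'\cdots\rangle+\langle\cdots aQa'\cdots\rangle
=\langle\cdots(aa')\cdots\rangle.
\end{equation}
To see this, substitute $E_{il}(aa')=E_{ij}(a)E_{jl}(a')-E_{jl}(a')E_{ij}(a)$,
with an unused index $j$, into the product defining the right hand side.

Secondly, put $\sigma(a)=\varphi(E_{11}(a))$. Applying $\varphi$ to
$[E_{12}(a),E_{21}(a')]$ gives
\begin{equation}
\langle aQa'P\rangle-\langle a'QaP\rangle=\omega(a,a')+\sigma(aa'-a'a).
\end{equation}

Thirdly, for $1\leq j\leq k+1$, write
$$\Theta_j(a_1,\dots,a_{2j})=a_1Qa_2Pa_3Qa_4P\cdots Pa_{2j-1}Qa_{2j},\qquad
\beta_j=\langle\Theta_jP\rangle.$$
In the product defining $\beta_j$, the factors $y_1,y_3,\dots,y_{2j-1}$ can all
be placed at the right end. Their indices are pairwise disjoint, so their
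product has a weight of norm $j$. By equation (3.5),
\begin{equation}
\beta_{k+1}=0.
\end{equation}

Next we define linear forms $\tau_j$ on $C_{2j-1}(A)$ for $1\leq j\leq k+1$,
and $\psi_j$ on $C_{2j}(A)$ for $1\leq j\leq k$. When $a_0\in A$, put
\begin{align*}
\tau_j(a_0,\dots,a_{2j-1})&=\beta_j(a_0,\dots,a_{2j-1})
-\beta_j(a_{2j-1},a_0,\dots,a_{2j-2}),\\
\psi_j(a_0,\dots,a_{2j})&=\langle a_0P\,\Theta_j(a_1,\dots,a_{2j})P\rangle.
\end{align*}
When $a_0=1$, put $\tau_j(1,a_1,\dots,a_{2j-1})=0$ and
$\psi_j(1,a_1,\dots,a_{2j})=\beta_j(a_1,\dots,a_{2j})$. We assert that
\begin{equation}
\psi_j\circ B=j\,\tau_j,\qquad \psi_j\circ b=\tau_{j+1}\qquad(1\leq j\leq k).
\end{equation}
The first identity follows from equation (3.2), since $\beta_j$ is invariant
under rotation of its arguments by two places. For the second one, fix
$a_1,\dots,a_{2j+1}\in A$ and consider the words
$$w_l=\Theta_l(a_1,\dots,a_{2l})\,P\,a_{2l+1}\,P\,
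\Theta_{j-l}(a_{2l+2},\dots,a_{2j+1}),\qquad0\leq l\leq j,$$
where a factor $\Theta_0$ is omitted together with the adjacent $P$. Inside any
word containing a further $P$, equation (3.7) gives
$$-(aa')Qa''+aQ(a'a'')=aQa'Pa''-aPa'Qa''.$$
Hence, inside such a word, the terms $i=2l-1$ and $i=2l$ of the following sum
add up to $w_l-w_{l-1}$, and so
$$\sum_{i=1}^{2j}(-1)^i\Theta_j(a_1,\dots,a_ia_{i+1},\dots,a_{2j+1})=w_j-w_0.$$
Put $\Theta'=\Theta_j(a_2,\dots,a_{2j+1})$ and
$\Theta''=\Theta_j(a_1,\dots,a_{2j})$, so that $w_0=a_1P\Theta'$ and
$w_j=\Theta''Pa_{2j+1}$. For $a_0\in A$, we obtain
\begin{align*}
\psi_j(b(a_0,\dots,a_{2j+1}))
&=\langle(a_0a_1)P\Theta'P\rangle-\langle a_0Pa_1P\Theta'P\rangle\\
&\quad+\langle a_{2j+1}Pa_0P\Theta''P\rangle
-\langle(a_{2j+1}a_0)P\Theta''P\rangle\\
&=\langle a_0Qa_1P\Theta'P\rangle-\langle a_{2j+1}Qa_0P\Theta''P\rangle
=\tau_{j+1}(a_0,\dots,a_{2j+1}).
\end{align*}
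For $a_0=1$, we obtain
$\langle w_0P\rangle+\langle(w_j-w_0)P\rangle-\langle w_jP\rangle=0$. All words
used have at most $2k+2=r$ letters. Thus equation (3.10) holds.

Now apply $\psi_j$ to $Bc_{2j-1}+bc_{2j+1}=0$. This gives
$\tau_{j+1}(c_{2j+1})=-j\,\tau_j(c_{2j-1})$. By equation (3.8),
$\tau_1(c_1)=\omega(c_1)+\sigma(bc_1)=\omega(c_1)$. Therefore
$$\tau_{k+1}(c_{2k+1})=(-1)^kk!\,\omega(c_1)\neq0,$$
which contradicts equation (3.9). This proves Claim 2.

\section{Cyclic homology and the Heisenberg group}

It remains to find essential cocycles on nilpotent algebras.

\medskip
\noindent{\bf Claim 3}\quad{\it For every $k\geq1$, there are a
finite-dimensional nilpotent algebra $A$ and a $k$-essential cyclic 1-cocycle
$\omega$ on $A$ such that $\n(A,\omega,r)$ has nilpotency class at most $3k+2$
for all $r$.}
\medskip

In fact, put $c=3k+2$. Let $\mathcal H$ be the algebra generated by invertible
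elements $U_i,V_i$ $(1\leq i\leq k)$, $W$ and $q$, subject to
\begin{equation}
U_iV_i=qV_iU_i,
\end{equation}
all other pairs of generators commuting. It is the group algebra of the product
of a discrete Heisenberg group and $\Z$. It is free over $\Q[q^{\pm1}]$ on the
ordered monomials in the $U_i,V_i,W$, and it is graded by their multidegree in
$\Z^{2k+1}$. Set
$$t=q-1,\qquad I=t\mathcal H.$$

Let $T:\mathcal H\rightarrow\Q[q^{\pm1}]$ be the projection to multidegree
zero. It is a trace. Let $D$ be the derivation which multiplies a monomial by
its degree in $W$. Then $T\circ D=0$. It follows that
\begin{equation}
\omega(a,a')=\text{the coefficient of $t^{c}$ in the expansion of $T(aDa')$ at
$t=0$}
\end{equation}
is a cyclic 1-cocycle on $I$. Since $\omega(t^c\mathcal H,I)=0$, it descends to
the nilpotent algebra $\bar I=I/t^c\mathcal H$. The chain
\begin{equation}
c_1=(t^{c-1}W^{-1},\,tW)-(t^{c-1}W,\,tW^{-1})\in C_1(I)
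\end{equation}
satisfies $bc_1=0$ and $\omega(c_1)=2$. We construct the remaining chains of
equation (3.3) in three steps.

Filter $\tilde I$ and $L=\mathcal H[t^{-1}]$ by the powers $t^n\mathcal H$, and
let $F^n$ denote the resulting total filtration on Hochschild chains. Both $b$
and $B$ preserve it. With
$E=\Q[U_i^{\pm1},V_i^{\pm1},W^{\pm1}]$ the commutative Laurent polynomial
algebra, we have
$$S:=\gr\tilde I=\Q\oplus tE[t],\qquad\gr L=E[t^{\pm1}]=S[t^{-1}].$$
The homology of $\gr^nC_*(I)$ is $HH_*(S)_n$, where the last subscript is the
degree in $t$.

\medskip
{\bf Step (I)}\quad We show that the natural map
\begin{equation}
HH_j(S)_n\longrightarrow HH_j(E[t^{\pm1}])_n
\end{equation}
is surjective for $n>j$ and bijective for $n>j+1$.

First, $\Tor_j^S(\Q,\Q)$ is concentrated in degree $j$. This is clear for
$j=0$. The augmentation ideal of $S$ is the module $E[t]$ with degrees raised
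by one. So $\Tor^S_{j+1}(\Q,\Q)$ is $\Tor^S_j(E[t],\Q)$ with degrees raised by
one. Now $\Tor_0^S(E[t],\Q)=E$ lies in degree zero. For $j\geq1$, the sequence
$0\to S\to E[t]\to E/\Q\to0$, whose last term is a trivial module in degree
zero, embeds $\Tor_j^S(E[t],\Q)$ into $(E/\Q)\otimes\Tor_j^S(\Q,\Q)$. The
assertion follows by induction.

The bimodule $S[t^{-1}]/S$ lies in degrees $\leq0$. It is a union of
sub-bimodules having finite filtrations with trivial quotients. Since
$H_j(S,\Q)=\Tor_j^S(\Q,\Q)$, the Hochschild homology $H_j(S,S[t^{-1}]/S)$ lies
in degrees $\leq j$. Moreover, $H_j(S,S[t^{-1}])=HH_j(S[t^{-1}])$ by
localization ([18], Section 1.1). The long exact sequence now gives the
statement about the map (4.4).

\medskip
{\bf Step (II)}\quad We cut the homology down by symmetry. The following maps
extend to automorphisms of $\mathcal H$ fixing the generators not mentioned:
the maps $(U_i,V_i)\mapsto(V_i,U_i^{-1})$, the permutations of the pairs
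$(U_i,V_i)$, and the involution $W\mapsto W^{-1}$. They generate a finite group.
Let $\mathcal C_*\subset C_*(I)$ consist of the chains of total multidegree
zero which are fixed by the maps of the first two kinds and change sign under
the involution. It is a filtered direct summand of $C_*(I)$, compatibly with
$b$ and $B$, and $c_1\in F^c\mathcal C_1$.

By the Hochschild-Kostant-Rosenberg theorem ([18], Section 3.2),
$HH_*(E[t^{\pm1}])$ is the algebra of differential forms. Put
$$\theta=\frac{dt}{t},\qquad\zeta=\frac{dW}{W},\qquad
\varpi=\sum_{i=1}^k\frac{dU_i}{U_i}\wedge\frac{dV_i}{V_i}.$$
The forms of multidegree zero and of degree $n$ in $t$ are $t^n$ times the
exterior algebra on $\theta,\zeta,dU_i/U_i,dV_i/V_i$. The $i$-th map of the
first kind is a quarter turn in the plane of $dU_i/U_i$ and $dV_i/V_i$. Hence
the forms with the symmetry defining $\mathcal C_*$ have the basis
\begin{equation}
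t^n\zeta\varpi^j\ \ (\text{a $(2j+1)$-form}),\qquad
t^n\theta\zeta\varpi^j\ \ (\text{a $(2j+2)$-form}),\qquad 0\leq j\leq k.
\end{equation}

Suppose that a Hochschild chain $x\in F^n$ of $L$ becomes a cycle in $\gr^n$.
Then $bx\in F^{n+1}$. Passing to homology classes, this defines an operator
$\partial$ on differential forms which raises the degree in $t$ by one. By
equation (4.1), $[U_i,V_i]=tV_iU_i$. So the commutator of $L$ induces on
$\gr L$ the Poisson bivector
$$\pi=t\sum_{i=1}^kU_iV_i\,\frac{\partial}{\partial U_i}\wedge
\frac{\partial}{\partial V_i}.$$
As observed by Brylinski ([19]), $\partial=\pm(\iota_\pi d-d\iota_\pi)$. Indeed,
forms are represented by antisymmetrized tensors, and on these $b$ is the
Chevalley-Eilenberg boundary of the commutator bracket ([18], Section 1.3). Its
leading term is Koszul's formula for $\iota_\pi d-d\iota_\pi$.

For $1\leq j\leq k$, we have $\iota_\pi\varpi^j=\kappa_jt\varpi^{j-1}$ with
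$\kappa_j=\pm j(k-j+1)\neq0$. Therefore
\begin{equation}
\partial(t^n\zeta\varpi^j)=\pm\big(n-(n+1)\big)\kappa_j\,
t^{n+1}\theta\zeta\varpi^{j-1}\neq0\qquad\text{for every }n.
\end{equation}

\medskip
{\bf Step (III)}\quad Let $\widehat{\mathcal C}_*$ be the completion of
$\mathcal C_*$ with respect to $F$. Let $1\leq j\leq k$ and $n\geq2j+2$. We show
that
\begin{equation}
y\in F^{n+1}\widehat{\mathcal C}_{2j},\quad by=0\quad\Longrightarrow\quad
y\in b\big(F^n\widehat{\mathcal C}_{2j+1}\big).
\end{equation}
By equation (4.5), the class of $y$ in $HH_{2j}(S)_{n+1}$ maps to a multiple of
$t^{n+1}\theta\zeta\varpi^{j-1}$. By equation (4.6), this form is $\partial$ of
a multiple of $t^n\zeta\varpi^j$. Since $n>2j+1$, Step (I) shows that the
latter form is represented by a cycle in $\gr^n\mathcal C_{2j+1}$. Lift this
cycle to $x\in F^n\mathcal C_{2j+1}$. Then $y-bx$ lies in $F^{n+1}$, and its
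class maps to zero under the map (4.4). That map is injective here, since
$n+1>2j+1$. So, after changing $x$ by an element of
$F^{n+1}\mathcal C_{2j+1}$, we have $y-bx\in F^{n+2}$. Repeating the argument
with $n+1,n+2,\dots$ and summing the corrections proves equation (4.7).

We now construct $c_{2j+1}\in F^{c-j}\widehat{\mathcal C}_{2j+1}$ by induction
on $j\leq k$. Given $c_{2j-1}$, the chain
$y=-Bc_{2j-1}\in F^{c-j+1}\widehat{\mathcal C}_{2j}$ satisfies
$by=Bbc_{2j-1}=0$, because $bc_{2j-1}$ is zero or lies in the image of $B$.
Moreover,
$$n=c-j=3k+2-j\geq2j+2.$$
Hence equation (4.7) provides $c_{2j+1}$ with $bc_{2j+1}=-Bc_{2j-1}$.

The subspace $F^{(j+1)c}C_j(I)$ is spanned by tensors with at least one entry in
$t^c\mathcal H$, so it maps to zero in $C_j(\bar I)$. Thus our chains have
well-defined images in $C_*(\bar I)$, and these images satisfy equation (3.3).
They involve finitely many elements of $\bar I$. Let $A$ be the subalgebra
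generated by these elements. It is nilpotent and finitely generated, hence
finite-dimensional, and the restriction of $\omega$ to $A$ is $k$-essential.

Finally, let $\n^{(i)}=M_r\big(A\cap(t^i\mathcal H/t^c\mathcal H)\big)\oplus\Q z$
for $1\leq i\leq c$, and $\n^{(i)}=0$ for $i>c$. By equation (4.2),
$\omega(t^i\mathcal H,t^j\mathcal H)=0$ when $i+j>c$. So
$[\n^{(i)},\n^{(j)}]\subset\n^{(i+j)}$, and $\n^{(1)}=\n(A,\omega,r)$ has class
at most $c$. This proves Claim 3.

\medskip
Now we can prove the theorem. Take $A$ and $\omega$ from Claim 3, and set
\begin{equation}
\Gamma_k=\Gamma\big(\n(A,\omega,2k+2)\big).
\end{equation}
This group is torsion-free, polycyclic and of class at most $3k+2$. If a
subgroup $\Gamma'$ of finite index in $\Gamma_k\times\Lambda$ had
$\delta(\Gamma')\leq k$, then Claim 1 would give a module satisfying equation
(2.4). Claim 2 excludes such a module. Hence $\delta(\Gamma')\geq k+1$.

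\section{Summary}

We have shown that there is no uniform bound for the degree in the theorem of
Dekimpe and Igodt, and that a bound cannot be restored by taking direct
products or subgroups of finite index. Together with equation (1.2), the
theorem gives
\begin{equation}
\Big\lfloor\frac{c+1}{3}\Big\rfloor\ \leq\
\max\{\delta(\Gamma)\mid\Gamma\ \text{has class at most}\ c\}\ \leq\ c-1
\qquad(c\geq2).
\end{equation}
For $c\leq4$ the lower bound is trivial, and for $c\geq5$ one takes
$k=\lfloor(c-2)/3\rfloor$. For example, there is a polycyclic group of class at
most eight with no quadratic crystallographic action.

On the other hand, $\Gamma_k$ is a cocompact lattice in the simply connected
solvable Lie group $(N\times N)\rtimes\R^r$. So this Lie group has no simply
transitive action by polynomial maps of degree at most $k$. For $k=1$, this
says that its Lie algebra has no compatible complete left-symmetric structure.

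The argument does not determine the exact constant in equation (5.1). It also
uses the semisimple automorphisms $s_m$ in an essential way, so the groups
$\Gamma_k$ are not virtually nilpotent.

\begin{center}{\bf References}\end{center}
\begin{description}
\item[{[1]}] J. Milnor, On fundamental groups of complete affinely flat
manifolds, Adv. Math. 25 (1977) 178-187.
\item[{[2]}] D. Burde, Left-symmetric algebras, or pre-Lie algebras in geometry
and physics, Cent. Eur. J. Math. 4 (2006) 323-357.
\item[{[3]}] J. Scheuneman, Affine structures on three-step nilpotent Lie
algebras, Proc. Amer. Math. Soc. 46 (1974) 451-454.
\item[{[4]}] Y. Benoist, Une nilvari\'et\'e non affine, J. Diff. Geom. 41
(1995) 21-52.
\item[{[5]}] D. Burde, F. Grunewald, Modules for certain Lie algebras of
maximal class, J. Pure Appl. Algebra 99 (1995) 239-254.
\item[{[6]}] K. Dekimpe, P. Igodt, K.B. Lee, Polynomial structures for
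nilpotent groups, Trans. Amer. Math. Soc. 348 (1996) 77-97.
\item[{[7]}] K. Dekimpe, P. Igodt, Polycyclic-by-finite groups admit a
bounded-degree polynomial structure, Invent. Math. 129 (1997) 121-140.
\item[{[8]}] K. Dekimpe, Solvable Lie algebras, Lie groups and polynomial
structures, Compositio Math. 121 (2000) 183-204.
\item[{[9]}] Y. Benoist, K. Dekimpe, The uniqueness of polynomial
crystallographic actions, Math. Ann. 322 (2002) 563-571.
\item[{[10]}] K. Dekimpe, Any virtually polycyclic group admits a NIL-affine
crystallographic action, Topology 42 (2003) 821-832.
\item[{[11]}] O. Baues, Infra-solvmanifolds and rigidity of subgroups in
solvable linear algebraic groups, Topology 43 (2004) 903-924.
\item[{[12]}] C. Kassel, J.-L. Loday, Extensions centrales d'alg\`ebres de Lie,
Ann. Inst. Fourier 32 (1982) 119-142.
\item[{[13]}] A. Connes, Non-commutative differential geometry, Publ. Math.
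IH\'ES 62 (1985) 41-144.
\item[{[14]}] D. Quillen, Cyclic homology and algebra extensions, K-Theory 3
(1989) 205-246.
\item[{[15]}] T.G. Goodwillie, Cyclic homology, derivations, and the free
loopspace, Topology 24 (1985) 187-215.
\item[{[16]}] D. Burghelea, The cyclic homology of the group rings, Comment.
Math. Helv. 60 (1985) 354-365.
\item[{[17]}] M.S. Raghunathan, Discrete subgroups of Lie groups, Springer,
Berlin (1972).
\item[{[18]}] J.-L. Loday, Cyclic homology, 2nd edition, Springer, Berlin
(1998).
\item[{[19]}] J.-L. Brylinski, A differential complex for Poisson manifolds,
J. Diff. Geom. 28 (1988) 93-114.
\end{description}

\end{document}
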